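\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\game}{\mathcal{G}}

\begin{document}

\title{Perfect Strategies for Multiplayer XOR Games\\ via Nilpotent Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In an XOR game, several players who cannot communicate must answer questions with bits of a prescribed parity. Bene Watts and Helton proved that, for three players, the existence of a perfect commuting-operator strategy is decidable in polynomial time and implies the existence of a perfect finite-dimensional strategy. For more players, both decidability and the need for infinite dimension were left open. We settle both questions for every number of players and every modulus. If an XOR game has commuting-operator value one, then it has a perfect tensor-product strategy of finite dimension. This property is decidable, and it is decidable in polynomial time when the number of players and the modulus are fixed. To establish these results, we combine word substitutions in free groups with Curtis's connectivity theorem for simplicial groups. Our strategies come from nilpotent groups whose class is bounded in terms of the number of players. Using homotopy groups of spheres, we also show that no single class suffices for all numbers of players.
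\end{abstract}

\section{Introduction and Summary of Results}

In the 1980s, Tsirelson \cite{Tsi} described the quantum correlations between two parties whose measurements take the values $\pm1$. His description implies that the entangled value of a two-player XOR game is attained in finite dimension and is given by a semidefinite program. Moreover, such a game can be won with certainty using entanglement only if it can be won with certainty without it \cite{CHTW}. With three or more players, entanglement does make a difference to perfect play, as the GHZ game and Mermin's generalizations of it show \cite{Mer}. Which multiplayer XOR games can be won with certainty, and what kind of entanglement does this take?

For closely related games the answers are as bad as possible. Slofstra \cite{Slo1,Slo2} proved that perfect play in linear system games is undecidable, that it can require infinite dimension, and that finite-dimensional strategies can approach value one without attaining it. There are even games with a perfect commuting-operator strategy on which all finite-dimensional strategies stay bounded away from one \cite{JNVWY}, and a linear system game of this kind was exhibited recently \cite{GYZ}.

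For XOR games, Bene Watts, Harrow, Kanwar and Natarajan \cite{WHKN} showed that the commuting-operator value is one exactly when the game has no \emph{refutation}, a product of clauses in which the questions of every player cancel but the signs do not. They gave a polynomial-time algorithm for games that are symmetric under permutations of the players. Bene Watts and Helton \cite{WH} then solved the case of three players, without any symmetry assumption. In both cases the perfect games can be won by measuring a GHZ state with one qubit per player. This is false in general, as a six-player example in \cite{WHKN} shows. The search for a refutation is a subgroup membership problem in a direct product of free groups, and such problems are undecidable in general \cite{Mih}. For four or more players it has remained open, to our knowledge, whether perfect play is decidable and whether it can require infinite dimension.

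In this paper we answer both questions. For every number $k$ of players, we prove that an XOR game of commuting-operator value one has a perfect tensor-product strategy of finite dimension. We prove that this property is decidable, and decidable in polynomial time for each fixed $k$. The same holds when parities are replaced by sums modulo any fixed integer. In our strategies, the products of pairs of a player's observables generate a nilpotent group of class bounded in terms of $k$; the one-qubit strategies of \cite{WHKN,WH} are abelian in this sense. We also prove that the class must grow with $k$. Our bound on the class, and hence on the exponent of the running time, is very large, and we make no attempt to optimize it.

Related questions appear in the work of Atserias, Kolaitis and Severini \cite{AKS}, who classified the Boolean constraint languages that separate classical, finite-dimensional and infinite-dimensional satisfiability. They exclude such gaps by manipulating non-commutative identities. They transport operator solutions by substituting gadgets for constraints, and by \emph{closure operations}, which preserve all constraints because they treat all variables alike. XOR games lie outside their classification, since the equations of a game hold only on one vector. Our substitutions resemble closure operations, but are applied to refutations in place of solutions. Substituting the same one-variable word into every clause respects the cancellations of all players at once. We design such substitutions to remove, one degree at a time, the errors in a refutation that is valid only modulo long commutators.

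The errors of degree zero need a different tool, namely Curtis's connectivity theorem \cite{Cur}. The link between intersections of normal subgroups and homotopy groups on which we draw is due to Wu \cite{Wu} and to Ellis and Mikhailov \cite{EM}. That nilpotent quotients govern subgroups of a direct product that project onto all pairs of factors is known from \cite{BHMS}; the subgroups that come from games need not have this property. Finally, our induction over sets of players is modeled on the primary decomposition of products of linear ideals, due to Conca and Herzog \cite{CH}.

\section{Definitions and Technical Background}

\subsection{Notation}

We write $[n]=\{1,\ldots,n\}$ and $[g,h]=ghg^{-1}h^{-1}$. The lower central series of a group $G$ is given by $\gamma_1(G)=G$ and $\gamma_{n+1}(G)=[G,\gamma_n(G)]$. If $M$ is normal in $G$, then so is each $\gamma_n(M)$. The abelianization of $G$ is $G^{\mathrm{ab}}$, and its integral group ring is $\Z[G]$. Throughout, $d\geq2$ is an integer, $\zeta=\exp(2\pi\sqrt{-1}/d)$, and $\mu_d$ is the group generated by $\zeta$.

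\subsection{Games, Strategies and Values}

A \emph{$k$-player XOR game modulo $d$} consists of a finite non-empty set $E$ of clauses, surjections $p_i:E\to X_i$ onto sets of questions for $i\in[k]$, and a function $\tau:E\to\Z_d$. A clause $e$ is drawn uniformly at random. Player $i$ receives $p_i(e)$ and answers with an element of $\Z_d$. The players win if their answers add up to $\tau(e)$. Ordinary XOR games are the case $d=2$. Any other distribution of full support would give the same results.

A \emph{commuting-operator strategy} consists of a Hilbert space $\mathcal H$, a unit vector $\psi$, and unitaries $A_{i,x}$, for $i\in[k]$ and $x\in X_i$, such that $A_{i,x}^d=I$ and operators of different players commute. The eigenvalue $\zeta^a$ stands for the answer $a$. The strategy is \emph{perfect} if it wins with probability one, that is, if
\begin{equation}\label{eq:perfect}
A_{1,p_1(e)}\cdots A_{k,p_k(e)}\,\psi=\zeta^{\tau(e)}\psi\qquad\text{for every }e\in E.
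\end{equation}
It is a \emph{finite-dimensional strategy} if $\mathcal H=\mathcal H_1\otimes\cdots\otimes\mathcal H_k$, each factor has finite dimension, and player $i$ acts only on $\mathcal H_i$. We write $\omega^*(\game)$ and $\omega^{**}(\game)$ for the suprema of the winning probability in the game $\game$ over finite-dimensional and commuting-operator strategies, respectively. Clearly $\omega^*(\game)\leq\omega^{**}(\game)$.

\subsection{Free Groups and Letter Maps}

For a pointed set $X$, let $F(X)$ be the free group on $X$ with the base point set equal to $1$. A \emph{letter map} is a homomorphism $F(X)\to F(Y)$ induced by a surjection of pointed sets. Its kernel is a \emph{letter kernel}. Thus a letter kernel is the normal closure of $\{xy^{-1}:x\sim y\}$ for an equivalence relation $\sim$ on $X$. The whole group is a letter kernel. So are products of letter kernels, and images of letter kernels under letter maps.

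\begin{lemma}\label{lem:basis}
Let $\pi:X\to Y$ be a surjection of pointed sets with a pointed section $\sigma$. Identify $Q=F(Y)$ with a subgroup of $F(X)$ through $\sigma$, and put $x^\circ=x\cdot(\sigma\pi x)^{-1}$. Then $F(X)$ is the free product of $Q$ and the free group on $\{x^\circ:x\notin\sigma Y\}$. The kernel of $F(X)\to Q$ is free on the elements
\[
\langle x,q\rangle=q\,x^\circ q^{-1}\qquad(x\notin\sigma Y,\ q\in Q).
\]
\end{lemma}

\begin{proof}
Replacing $x$ by $x^\circ$ for each $x\notin\sigma Y$ is an invertible change of basis. The kernel of the retraction $P*Q\to Q$ is the free product of the groups $qPq^{-1}$ for $q\in Q$.
\end{proof}

Let $V$ be the free abelian group on $X\setminus\sigma Y$. We identify the abelianization of this kernel with $\Z[Q]\otimes V$, sending $\langle x,q\rangle$ to $q\otimes x$. Conjugation by $f\in F(X)$ acts on it as left multiplication by $\pi(f)$.

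We also use the Magnus expansion \cite[Chapter~5]{MKS}. It sends each basis element $z$ of a free group $P$ to $1+\xi_z$ in the ring of non-commutative power series over $\Z$. An element $g$ lies in $\gamma_n(P)$ if and only if its expansion has no terms of degrees $1,\ldots,n-1$. In that case the terms of degree $n$ form a tensor $\ell_n(g)\in(P^{\mathrm{ab}})^{\otimes n}$. The map $\ell_n$ is a homomorphism on $\gamma_n(P)$ with kernel $\gamma_{n+1}(P)$, and every endomorphism $\theta$ of $P$ satisfies
\begin{equation}\label{eq:natural}
\ell_n(\theta g)=(\theta^{\mathrm{ab}})^{\otimes n}\,\ell_n(g).
\end{equation}

\subsection{Refutations}\label{sec:refutations}

For a set $X$, let $\Gamma(X)=\langle g_x\ (x\in X)\mid g_x^d=1\rangle$. A game gives homomorphisms
\[
p_i:\Gamma(E)\to\Gamma(X_i),\quad g_e\mapsto g_{p_i(e)},\qquad\qquad
\sgn:\Gamma(E)\to\mu_d,\quad g_e\mapsto\zeta^{\tau(e)}.
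\]
Let $F\subseteq\Gamma(E)$ and $F_i\subseteq\Gamma(X_i)$ be the kernels of the homomorphisms to $\Z_d$ that send every generator to $1$. Note that $F=p_i^{-1}(F_i)$.

Fix a clause $e_0$. By the Reidemeister--Schreier method, $F$ is generated by the elements $y_{e,j}=g_{e_0}^{j}g_eg_{e_0}^{-j-1}$, for $e\neq e_0$ and $0\leq j<d$, subject only to $y_{e,0}\cdots y_{e,d-1}=1$. Passing to partial products, we see that $F$ is free on
\[
g_e^{\,j}g_{e_0}^{-j}\qquad(e\neq e_0,\ 1\leq j<d).
\]
The group $F_i$ has the analogous basis, with $p_i(e_0)$ in place of $e_0$. With these bases, each $p_i:F\to F_i$ is a letter map.

A \emph{refutation} is an element $w\in F$ such that $\sgn(w)\neq1$ and $p_i(w)=1$ for all $i$. This notion is from \cite{WHKN}; see \cite{WH,WHK} for formulations in terms of groups. A \emph{$c$-refutation} is an element $w\in F$ such that $\sgn(w)\neq1$ and $p_i(w)\in\gamma_c(F_i)$ for all $i$. A strategy gives a representation $g_x\mapsto A_{i,x}$ of each $\Gamma(X_i)$. We say that it has \emph{class less than $c$} if each $\gamma_c(F_i)$ acts as the identity.

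\begin{lemma}\label{lem:sound}
If $\game$ has a refutation, then $\omega^{**}(\game)<1$. If $\game$ has a $c$-refutation, then it has no perfect strategy of class less than $c$.
\end{lemma}

\begin{proof}
Suppose that a strategy loses with probability at most $\epsilon$ on each clause. Then the two sides of~\eqref{eq:perfect} are at distance at most $2\sqrt\epsilon$. Let $w=g_{e_1}\cdots g_{e_L}$ be such that every $p_i(w)$ acts as the identity. Applying the $L$ approximate equations in turn gives $|1-\sgn(w)|\leq2L\sqrt\epsilon$. Both statements follow.
\end{proof}

\section{Curtis's Connectivity Theorem}

\subsection{Statement}

We refer to \cite{GJ} for simplicial homotopy theory. Simplicial groups are Kan complexes, and their surjective homomorphisms are Kan fibrations. For a pointed simplicial set $K$, Milnor's construction $F[K]$ is the simplicial group that is $F(K_n)$ in degree $n$. It is a model of the loop space $\Omega\Sigma K$, and $\pi_0F[K]=F(\pi_0K)$. The following is a special case of Curtis's theorem on connected free simplicial groups.

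\begin{theorem}[\cite{Cur}]\label{thm:curtis}
Let $K$ be a connected pointed simplicial set, let $m\geq1$, and let $c\geq2^m$. Then $\pi_j(\gamma_cF[K])$ is trivial for $0\leq j\leq m-1$.
\end{theorem}

\subsection{An Application: Simultaneous Lifting}

\begin{lemma}\label{lem:lift}
Let $\pi:F\to Q=F(Y)$ be a letter map, let $M_1,\ldots,M_t$ be letter kernels in $F$, let $t,b\geq1$, and let $c\geq2^{tb}$. Every $u\in\bigcap_{s}\gamma_c(\pi M_s)$ has a preimage in $\bigcap_s\gamma_b(M_s)$.
\end{lemma}

\begin{proof}
Put $m=tb$, and choose a map $s:[m]\to[t]$ that takes each value $b$ times. Let $\sim_l$ be the equivalence relation on $Y$ that defines $L_l=\pi M_{s(l)}$.

\smallskip\noindent\emph{A cube of simplicial groups.}
Let $K_l$ be the simplicial set whose $n$-simplices are the tuples $(y_0,\ldots,y_n)$ within one class of $\sim_l$. Let $E_l$ consist of the tuples $(y;y_0,\ldots,y_n)$ within one class. Faces and degeneracies delete and repeat the entries $y_0,\ldots,y_n$. Both simplicial sets contain the discrete set $Y$ as the constant tuples, and forgetting $y$ gives a map $E_l\to K_l$ that fixes $Y$. Note that $\pi_0E_l=Y$, through the entry $y$, while $\pi_0K_l=Y/{\sim_l}$.

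For $R\subseteq[m]$, let $Z_R$ be obtained by gluing along $Y$ the $K_l$ with $l\in R$ and the $E_l$ with $l\notin R$. Put $G_R=F[Z_R]$. The forgetful maps give a commuting cube of homomorphisms $G_R\to G_{R'}$ for $R\subseteq R'$, and $\pi_0G_R=Q/\prod_{l\in R}L_l$.

Let $G_R^\circ$ be the kernel of $G_R\to\pi_0G_R$. Choose one vertex in each component of $Z_R$, including the base point, and apply Lemma~\ref{lem:basis} in every degree. It shows that $G_R^\circ$ is Milnor's construction on a wedge of copies of the connected simplicial set obtained from $Z_R$ by identifying the chosen vertices. By Theorem~\ref{thm:curtis}, the group $C_R=\gamma_c(G_R^\circ)$ is $(m-1)$-connected. The maps of the cube send $C_R$ into $C_{R'}$. We regard $u\in F(Y)$ as a vertex of every $G_R$. It lies in $C_R$ whenever $R\neq\emptyset$, because $u\in\gamma_c(L_l)$ and $L_l\subseteq G_R^\circ$ for $l\in R$.

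\smallskip\noindent\emph{Compatible null-homotopies.}
For $R\subseteq[j]$, let $G_R^j$ be the subgroup of those elements of $G_R$ that map to $1$ in $G_{R\cup\{l\}}$ for every $l>j$. Put $\square^R=(\Delta^1)^R$. A \emph{$j$-system} is a family of simplicial maps $h_R:\square^R\to G_R^j$, for $R\subseteq[j]$, such that for each $l\in R$:
\begin{enumerate}\itemsep=0pt
\item on the face where coordinate $l$ is $0$, the map $h_R$ is the image of $h_{R\setminus\{l\}}$;
\item on the face where coordinate $l$ is $1$, the map $h_R$ is constantly $1$.
\end{enumerate}
There is an $m$-system with $h_\emptyset=u$. Indeed, we construct $h_R$ with values in $C_R$ by induction on $|R|\geq1$. The two conditions consistently prescribe $h_R$ on $\partial\square^R$, which is a sphere of dimension at most $m-1$. The map extends because $C_R$ is an $(m-1)$-connected Kan complex.

Next we turn a $j$-system into a $(j-1)$-system without changing the component of $h_\emptyset$ in $G_\emptyset$. For $R\subseteq[j-1]$, the homomorphism $G_R^j\to G_{R\cup\{j\}}^j$ has kernel $G_R^{j-1}$. It is surjective: in each degree, the map $(y_0,\ldots,y_n)\mapsto(y_0;y_0,\ldots,y_n)$ from $K_j$ to $E_j$ induces a section that commutes with the maps in the other directions. Hence it is a Kan fibration.

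By induction on $|R|$, we lift $h_{R\cup\{j\}}$ to a map $H_R:\square^R\times\Delta^1\to G_R^j$. We require that $H_R$ equal $h_R$ on $\square^R\times\{0\}$, and that on the two faces in each direction $l\in R$ it equal the image of $H_{R\setminus\{l\}}$ and $1$, respectively. These requirements agree on overlaps and are compatible with $h_{R\cup\{j\}}$. The lift exists because the inclusion of $(\partial\square^R\times\Delta^1)\cup(\square^R\times\{0\})$ in $\square^R\times\Delta^1$ is anodyne. The restrictions of the $H_R$ to $\square^R\times\{1\}$ form a $(j-1)$-system, and $H_\emptyset$ joins the old $h_\emptyset$ to the new one.

After $m$ steps we have a vertex $u'$ of $G_\emptyset$ that maps to $u$ in $\pi_0G_\emptyset=Q$ and to $1$ in every $G_{\{l\}}$.

\smallskip\noindent\emph{The preimage.}
The group of vertices of $G_\emptyset$ is the free product of $Q$ and the free group on the elements $z=(y;y_0)\,y_0^{-1}$, where $(y;y_0)$ is a vertex of some $E_l$ with $y\neq y_0$. Call $l$ the \emph{index} of $z$. The map to $G_{\{l\}}$ deletes the generators of index $l$. The map to $\pi_0G_\emptyset$ sends $z$ to $yy_0^{-1}\in L_l$. Lift the latter map to a homomorphism $\lambda$ into $F$ that sends the generators of index $l$ into $M_{s(l)}$. Then $v=\lambda(u')$ satisfies $\pi(v)=u$.

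Fix $s\in[t]$, and let $B$ be the set of the $b$ indices $l$ with $s(l)=s$. Let $P$ be the normal closure of the generators with index in $B$. It contains $u'$, and it is free on the conjugates of these generators by words in the remaining generators. Deleting the basis elements of $P$ of any one index $l\in B$ sends $u'$ to $1$. Thus every non-constant monomial in the Magnus expansion of $u'$ involves all $b$ indices. Hence $u'\in\gamma_b(P)$. Since $\lambda(P)\subseteq M_s$, we get $v\in\gamma_b(M_s)$.
\end{proof}

\section{Corrections through Word Substitutions}\label{sec:corrections}

Throughout this section, $X$ is a finite pointed set, $F=F(X)$, and $S$ is a finite non-empty set of players. Each $i\in S$ has a letter map $p_i:F\to F_i$ with kernel $N_i$. We put
\[
M=\prod_{i\in S}N_i,\qquad Q=F/M=F(Y),\qquad U=\Z[Q].
\]
We fix a pointed section $\sigma:Y\to X$. Lemma~\ref{lem:basis} applies to $F\to Q$ with the section $\sigma$, and to $F_i\to Q$ with the section $p_i\sigma$. Thus $p_iM$ is free, its abelianization has the form $U\otimes V_i$, and $p_i\langle x,q\rangle=\langle p_ix,q\rangle$. The last element is $1$ when $p_ix$ lies in the image of the section.

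We are also given further letter kernels $M_1,\ldots,M_t$ in $F$, where $t\geq1$. We write $L_s$ for the image of $M_s$ in $Q$, and $J_s$ for the two-sided ideal of $U$ generated by $\{g-1:g\in L_s\}$. Our goal is the following lemma. It removes an error of degree $n$ in $M$, for all players in $S$ at once, by a correction that lies deep in every $M_s$.

\begin{lemma}\label{lem:correct}
Let $n,b\geq1$ and $c>ntb$. Let $w\in M$ be such that
\[
p_i(w)\in\gamma_n(p_iM)\cap\bigcap_{s\in[t]}\gamma_c(p_iM_s)\qquad\text{for every }i\in S.
\]
Then there is $v\in\bigcap_s\gamma_b(M_s)$ such that $p_i(wv^{-1})\in\gamma_{n+1}(p_iM)$ for every $i\in S$.
\end{lemma}

\subsection{A Partition of Unity}

A \emph{labeled monomial} is an expression
\begin{equation}\label{eq:monomial}
q_0(g_1-1)q_1\cdots(g_r-1)q_r,
\end{equation}
where $r\geq0$, each $q_j$ is in $Q$, and each $g_j$ carries one label $s\in[t]$ such that $g_j\in L_s$.

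\begin{lemma}\label{lem:unity}
For every $b\geq1$ there are additive maps $\varepsilon_A:U\to U$, for $A\subseteq[t]$, such that:
\begin{enumerate}\itemsep=0pt
\item $\sum_A\varepsilon_A=\id$;
\item every value of $\varepsilon_A$ is an integer combination of labeled monomials in which each label $s\in A$ occurs at least $b$ times;
\item $\varepsilon_A(J_s^{tb})=0$ for every $s\notin A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a vector $\beta$ of $t$ non-negative integers, let $|\beta|$ be the sum of its entries, and let $D=\{s:\beta_s>0\}$. By induction on $|\beta|$, we construct maps $\varepsilon_A^\beta$ that satisfy statement~1, statement~2 with $\beta_s$ in place of $b$, and statement~3 with $|\beta|$ in place of $tb$. In addition, $\varepsilon_A^\beta$ will vanish unless $A\supseteq[t]\setminus D$. The lemma is the case $\beta=(b,\ldots,b)$.

For $\beta=0$, let $\varepsilon^\beta_{[t]}$ be the identity and let the other maps be zero. Assume now that $\beta\neq0$. Let $\sim_s$ be the relation on $Y$ that defines $L_s$. Choose a representative $\rho(y)$ for each class of the equivalence relation generated by the $\sim_s$ with $s\in D$, with the base point representing its class. Then $\rho$ extends to a ring endomorphism of $U$, and $\rho(J_s)=0$ for $s\in D$. Telescoping along a path from $y$ to $\rho(y)$ gives
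\[
y-\rho(y)=\sum_{s\in D}\delta_s(y),
\]
where $\delta_s(y)$ is a sum of terms $y'-y''=(y'y''^{-1}-1)y''$ with $y'\sim_sy''$. We give these terms the label $s$.

We use a version of Fox's calculus \cite{Fox}. Since $Q$ is free, for each basis letter $y$ there is a unique additive map $\partial_y:U\to U\otimes U$ that sends $y$ to $1\otimes1$, sends the other basis letters to $0$, and satisfies
\[
\partial_y(u_1u_2)=\partial_y(u_1)\,(1\otimes u_2)+(\rho(u_1)\otimes1)\,\partial_y(u_2).
\]
Writing $\partial_yu=\sum u'\otimes u''$, we have
\begin{equation}\label{eq:taylor}
u-\rho(u)=\sum_y\sum u'\,(y-\rho(y))\,u''.
\end{equation}
Indeed, both sides are additive maps $T$ with $T(u_1u_2)=T(u_1)u_2+\rho(u_1)T(u_2)$, and they agree on letters.

Let $\beta-s$ denote $\beta$ with its $s$-th entry decreased by one, and define
\[
\varepsilon_A^\beta(u)=\mathbf 1_{A=[t]\setminus D}\;\rho(u)+\sum_y\sum_{s\in D}\sum u'\,\delta_s(y)\,\varepsilon_A^{\beta-s}(u'').
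\]
Statement~1 follows from~\eqref{eq:taylor}. Statement~2 holds because the first term is subject to no demand and $\delta_s(y)$ supplies one more label $s$. The additional vanishing condition is inherited.

For statement~3, let $s\notin A$. By the vanishing condition we may assume that $s\in D$. It suffices to consider $u=u_1u_2$ with $u_1\in J_s$ and $u_2\in J_s^{|\beta|-1}$. Since $\rho(u_1)=0$, we have $\rho(u)=0$ and $\partial_yu=\partial_y(u_1)(1\otimes u_2)$. Hence every $u''$ can be taken in $J_s^{|\beta|-1}$, and $\varepsilon_A^\beta(u)=0$ by induction.
\end{proof}

\subsection{Leading Terms of Long Commutators}

\begin{lemma}\label{lem:leading}
Let $i\in S$, $s\in[t]$ and $n,a\geq1$. If $g\in\gamma_n(p_iM)\cap\gamma_{na+1}(p_iM_s)$, then the image of $\ell_n(g)$ in $((U/J_s^a)\otimes V_i)^{\otimes n}$ is zero.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the tensor algebra of $(U/J_s^a)\otimes V_i$, modulo all terms of degree greater than $n$. Let $Q$ act on $\mathcal T$ by the algebra automorphisms induced by left multiplication on $U$. Let each $x^\circ$ act as left multiplication by the unit $1+(1\otimes x)$. By Lemma~\ref{lem:basis}, this defines an action of $F_i$ on the additive group of $\mathcal T$. The element $\langle x,q\rangle$ acts as left multiplication by $1+(q\otimes x)$. Hence $g\cdot1-1$ is the image of $\ell_n(g)$.

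Let $\mathcal T_h$ be spanned by the products $(u_1\otimes x_1)\cdots(u_j\otimes x_j)$ with $u_l\in J_s^{a_l}$ and $\sum_l(a_l+1)\geq h$. These subgroups are $F_i$-invariant, $\mathcal T_0=\mathcal T$, and $\mathcal T_{na+1}=0$. The elements $x^\circ$ and the elements of $L_s$ act trivially on every $\mathcal T_h/\mathcal T_{h+1}$. So does their normal closure $P$, which is the preimage of $L_s$ in $F_i$ and therefore contains $p_iM_s$. The identity $[f,f']-1=\big((f-1)(f'-1)-(f'-1)(f-1)\big)f^{-1}f'^{-1}$ now gives, by induction on $r$, that $(f-1)\mathcal T_h\subseteq\mathcal T_{h+r}$ for $f\in\gamma_r(P)$. Thus $g$ acts trivially on $\mathcal T$.
\end{proof}

\subsection{The Construction}

We turn the maps of Lemma~\ref{lem:unity} into gadgets. Given a labeled monomial~\eqref{eq:monomial}, lift each $q_j$ to an element $\tilde q_j$ of $F$, and lift each $g_j$ of label $s$ to an element $\tilde g_j$ of $M_s$. Read $q_j$ as the operation $z\mapsto\tilde q_jz\tilde q_j^{-1}$, read $g_j-1$ as the operation $z\mapsto[\tilde g_j,z]$, and compose these operations from right to left. The result is a word in one variable $z$ with constants from $F$. An integer combination of monomials is read as the corresponding product of powers of such words, in some fixed order.

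For each $A\subseteq[t]$ and $q\in Q$, fix an expression of $\varepsilon_A(q)$ as in Lemma~\ref{lem:unity}, and let $W_{A,q}(z)$ be the resulting word. It has the following properties.
\begin{enumerate}\itemsep=0pt
\item[(a)] $W_{A,q}(1)=1$ and $W_{A,q}(M)\subseteq M$.
\item[(b)] If $s\in A$, then all values of $W_{A,q}$ lie in $\gamma_b(M_s)$.
\item[(c)] For $i\in S$, let $p_iW_{A,q}$ be the word obtained by applying $p_i$ to the constants. It acts on $(p_iM)^{\mathrm{ab}}=U\otimes V_i$ as left multiplication by $\varepsilon_A(q)$.
\end{enumerate}
Properties (a) and (c) hold by construction. For (b), the first commutator with an element of $M_s$ produces an element of $M_s$, each later one advances one step in its lower central series, and all the other operations preserve normal subgroups.

For $B\subseteq[t]$, define an endomorphism $\theta_B$ of the free group $M$ by
\begin{equation}\label{eq:theta}
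\theta_B\langle x,q\rangle=\prod_{A:\,A\cap B=\emptyset}W_{A,q}(x^\circ),
\end{equation}
where the sets $A$ are taken in one fixed order. The words $W_{A,q}$ do not depend on $x$, and this makes $\theta_B$ behave as a closure operation. Precisely, for $i\in S$ the same formula with the words $p_iW_{A,q}$ defines an endomorphism $\theta_{B,i}$ of $p_iM$. By (a) and the identity $p_i(x^\circ)=(p_ix)^\circ$, we have
\begin{equation}\label{eq:closure}
p_i\circ\theta_B=\theta_{B,i}\circ p_i.
\end{equation}
By (c), the abelianization of $\theta_{B,i}$ is $\varphi_B\otimes\id$, where $\varphi_B=\sum_{A\cap B=\emptyset}\varepsilon_A$.

Finally, for a family $(z_B)_{B\subseteq[t]}$ of elements of a group, define its iterated difference by $\nabla_0=z_\emptyset$ and
\[
\nabla_t\big((z_B)_{B\subseteq[t]}\big)=\nabla_{t-1}\big((z_B)_{B\subseteq[t-1]}\big)\cdot\nabla_{t-1}\big((z_{B\cup\{t\}})_{B\subseteq[t-1]}\big)^{-1}.
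\]
In an abelian group this is $\sum_B(-1)^{|B|}z_B$. In any group, induction on $t$ shows that it equals $1$ if there is an $s$ such that $z_B=z_{B\cup\{s\}}$ for all $B$.

\subsection{Correctness: The Error Cancels}

\begin{proof}[Proof of Lemma~\ref{lem:correct}]
Let $v=\nabla_t((\theta_Bw)_{B\subseteq[t]})$. Fix $s\in[t]$. The products~\eqref{eq:theta} for $B$ and for $B\cup\{s\}$ differ only in factors with $s\in A$. By (b), the homomorphisms $\theta_B$ and $\theta_{B\cup\{s\}}$ agree modulo $\gamma_b(M_s)$. Hence $v\in\gamma_b(M_s)$.

Now fix $i\in S$ and put $g=p_i(w)$. By~\eqref{eq:closure}, the element $p_i(v)$ is the iterated difference of the elements $\theta_{B,i}(g)$, which all lie in $\gamma_n(p_iM)$. By~\eqref{eq:natural},
\[
\ell_n(p_iv)=\sum_{B\subseteq[t]}(-1)^{|B|}(\varphi_B\otimes\id)^{\otimes n}\,\ell_n(g).
\]
If $s\in B$, then $\varphi_B$ factors through $U/J_s^{tb}$ by Lemma~\ref{lem:unity}. Since $c>ntb$, Lemma~\ref{lem:leading} shows that the term of $B$ vanishes. Only $B=\emptyset$ remains, and $\varphi_\emptyset=\id$. Therefore $\ell_n(p_iv)=\ell_n(g)$, which means that $p_i(wv^{-1})\in\gamma_{n+1}(p_iM)$.
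\end{proof}

\section{Perfect Strategies via Nilpotent Groups}

We can now state the main result.

\begin{theorem}\label{thm:main}
There is a computable function $c(k)$ such that, for every $d\geq2$ and every $k$-player XOR game $\game$ modulo $d$, the following statements are equivalent.
\begin{enumerate}\itemsep=0pt
\item $\game$ has a perfect finite-dimensional strategy of class less than $c(k)$.
\item $\omega^*(\game)=1$.
\item $\omega^{**}(\game)=1$.
\item $\game$ has no refutation.
\item $\game$ has no $c(k)$-refutation.
\end{enumerate}
\end{theorem}

The implications from 1 to 2 and from 2 to 3 are immediate, and the implication from 3 to 4 is in Lemma~\ref{lem:sound}. The rest of the proof has two parts. First we turn a $c(k)$-refutation into a refutation. Then we build a strategy when there is no $c(k)$-refutation.

\subsection{From Approximate to Exact Refutations}

\begin{theorem}\label{thm:group}
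For all $k,b\geq1$ there is an integer $c=c(k,b)\geq b$, computable from $k$ and $b$, such that for every finite pointed set $X$ and all letter kernels $N_1,\ldots,N_k$ in $F=F(X)$,
\[
\bigcap_{i=1}^kN_i\,\gamma_c(F)\ \subseteq\ \Big(\bigcap_{i=1}^kN_i\Big)\,\gamma_b(F).
\]
\end{theorem}

\begin{proof}
Let $p_i:F\to F/N_i$ be the quotient maps. Put $r=2^k$, and list the non-empty subsets of $[k]$ as $S_2,\ldots,S_r$, in order of non-increasing size. Put $M_1=F$, and $M_s=\prod_{i\in S_s}N_i$ for $s\geq2$.

Say that $w\in F$ is \emph{$(t,0,a)$-small} if $p_i(w)\in\gamma_a(p_iM_s)$ for all $i\in[k]$ and $s\leq t$. For $t<r$ and $n\geq1$, say that $w$ is \emph{$(t,n,a)$-small} if, in addition, $p_i(w)\in\gamma_n(p_iM_{t+1})$ for all $i\in S_{t+1}$.

\smallskip\noindent{\bf Claim 1:}
Let $1\leq t<r$, $n\geq0$ and $a\geq1$. Put $a'=2^{ta}$ if $n=0$, and $a'=nta+1$ otherwise. If $w$ is $(t,n,a')$-small, then $wv^{-1}$ is $(t,n+1,a)$-small for some $v\in\gamma_a(F)$.

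\smallskip
Write $S=S_{t+1}$ and $M=M_{t+1}$. Suppose first that $n=0$. The map $\pi:F\to F/M$ factors through $p_i$ for any $i\in S$, so $\pi(w)\in\bigcap_{s\leq t}\gamma_{a'}(\pi M_s)$. Lemma~\ref{lem:lift} gives $v\in\bigcap_{s\leq t}\gamma_a(M_s)$ with $wv^{-1}\in M$. Suppose next that $n\geq1$. Then $w\in M$, because $p_i(w)\in p_iM$ and $N_i\subseteq M$ for $i\in S$. Lemma~\ref{lem:correct} gives $v\in\bigcap_{s\leq t}\gamma_a(M_s)$ with $p_i(wv^{-1})\in\gamma_{n+1}(p_iM)$ for all $i\in S$. In both cases $wv^{-1}$ is $(t,0,a)$-small because $a'\geq a$, and $v\in\gamma_a(F)$ because $M_1=F$. This proves the claim.

\smallskip\noindent{\bf Claim 2:}
If $w$ is $(t,a,a)$-small, then it is $(t+1,0,a)$-small.

\smallskip
Only the players $i\notin S_{t+1}$ need checking. For such a player, $S_{t+1}\cup\{i\}=S_s$ for some $s\leq t$. Then $p_iM_{t+1}=p_iM_s$, and the required condition is already known.

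\smallskip
Apply Claim~1 for $n=0,\ldots,a-1$, choosing the parameters backwards so that the last one is $a$, and then apply Claim~2. This gives a computable number $f_t(a)\geq a$ such that every $(t,0,f_t(a))$-small element is congruent modulo $\gamma_a(F)$ to a $(t+1,0,a)$-small element. Put $c=f_1(f_2(\cdots f_{r-1}(b)\cdots))$.

An element of $\bigcap_iN_i\gamma_c(F)$ is $(1,0,c)$-small. It is therefore congruent modulo $\gamma_b(F)$ to an $(r,0,b)$-small element $w'$. Every $N_i$ occurs among the $M_s$, and $p_iN_i$ is trivial. Hence $p_i(w')=1$ for all $i$.
\end{proof}

We set $c(k)=c(k,2)$. Let $w$ be a $c(k)$-refutation of $\game$. The maps $p_i:F\to F_i$ of Section~\ref{sec:refutations} are letter maps, so Theorem~\ref{thm:group} gives $w'\equiv w$ modulo $\gamma_2(F)$ with $p_i(w')=1$ for all $i$. Since $\mu_d$ is abelian, $\sgn(w')=\sgn(w)\neq1$. Thus $w'$ is a refutation, and statement~4 of Theorem~\ref{thm:main} implies statement~5.

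\subsection{Finite-Dimensional Strategies}

Assume that $\game$ has no $c$-refutation, where $c=c(k)$. Put $\bar\Gamma_i=\Gamma(X_i)/\gamma_c(F_i)$, and let $H$ be the image of $\Gamma(E)$ in
\[
\bar\Gamma_1\times\cdots\times\bar\Gamma_k\times\mu_d
\]
under $(p_1,\ldots,p_k,\sgn)$. Since $F=p_i^{-1}(F_i)$, the assumption says that $H\cap\mu_d$ is trivial.

The product is finitely generated and has a nilpotent subgroup of finite index. By Mal'cev's theorem \cite{Mal}, every subgroup of such a group is an intersection of subgroups of finite index. As $\mu_d$ is finite, there is a normal subgroup $K$ of finite index such that $HK\cap\mu_d$ is trivial. Let $G_i$ be the finite group $\bar\Gamma_i/(K\cap\bar\Gamma_i)$. The image of $H$ in $G_1\times\cdots\times G_k\times\mu_d$ still meets $\mu_d$ trivially. It is therefore the graph of a homomorphism $\chi:H_0\to\mu_d$ on a subgroup $H_0$ of $G_1\times\cdots\times G_k$.

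Let $\mathcal H_i=\mathbb C[G_i]$, let $A_{i,x}$ be left translation by the image of $g_x$, and let
\[
\psi=|H_0|^{-1/2}\sum_{h=(h_1,\ldots,h_k)\in H_0}\chi(h)^{-1}\;h_1\otimes\cdots\otimes h_k.
\]
Every $h\in H_0$ satisfies $h\psi=\chi(h)\psi$. Taking for $h$ the image of $g_e$ gives~\eqref{eq:perfect}. The strategy has class less than $c$ by construction. Thus statement~5 implies statement~1, and Theorem~\ref{thm:main} is proved. \qed

\section{Further Applications}

\subsection{Deciding Perfect Play}

\begin{theorem}\label{thm:algorithm}
Given $k$, $d$ and a $k$-player XOR game $\game$ modulo $d$, it is decidable whether $\omega^*(\game)=1$ or, equivalently, whether $\omega^{**}(\game)=1$. For fixed $k$ and $d$, this is decidable in time polynomial in the number of clauses.
\end{theorem}

\begin{proof}
Put $c=c(k)$. Represent $w\in F$ by the tuple that consists of $\sgn(w)$ and the Magnus expansions of $p_1(w),\ldots,p_k(w)$, with all terms of degree at least $c$ dropped. These tuples form a nilpotent group $H_1$ of class less than $c$, generated by the images of the basis of $F$. Let $H_j$ be the subgroup in which the expansions have no terms of degrees $1,\ldots,j-1$. Then $H_c\subseteq\mu_d$, and by Theorem~\ref{thm:main} the value is one if and only if $H_c$ is trivial.

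Suppose that we have generators $a_1,\ldots,a_r$ of $H_j$, where $j<c$. The coefficients of degree $j$ define a homomorphism $\ell$ from $H_j$ to a free abelian group, with kernel $H_{j+1}$. Compute a basis of the lattice $\{z\in\Z^r:\sum_lz_l\,\ell(a_l)=0\}$. Every element of $H_j$ has the form $a_1^{z_1}\cdots a_r^{z_r}$ modulo $[H_j,H_j]$. Hence $H_{j+1}$ is generated by these products for $z$ in the basis, together with $[H_j,H_j]$. The latter group is generated by the left-normed commutators of $a_1,\ldots,a_r$ of weights $2,\ldots,c-1$. After $c-1$ rounds we have generators of $H_c$.

For fixed $k$ and $d$, the expansions have polynomially many coefficients. The lattice basis can be computed in polynomial time \cite{KB}. Powers of an expansion $a$ are computed from $a^z=\sum_{l<c}\binom zl(a-1)^l$. Thus each round takes time polynomial in the size of its input, and the number of rounds is constant.
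\end{proof}

\subsection{Games from Homotopy Groups of Spheres}

For $d=2$ and three players, strategies of class less than $2$ suffice \cite{WH}. We show that no bound on the class works for all numbers of players.

\begin{theorem}\label{thm:unbounded}
For every $c\geq2$ there is an XOR game modulo $2$ that has a perfect finite-dimensional strategy, but no perfect commuting-operator strategy of class less than $c$.
\end{theorem}

\begin{proof}
The stable homotopy groups of spheres contain elements whose orders are arbitrarily large powers of $2$ \cite{Ada}. Choose such an element $\beta$, in a stem $r\geq1$, so that $\alpha=c!\,\beta$ is non-zero. The order of $\alpha$ is even. Put $a=r+2$ and $n=a+r+1$. By Freudenthal's theorem, we may regard $\alpha$ and $\beta$ as elements of $\pi_{n-1}(S^a)\cong\pi_n(S^{a+1})$.

Let $(K,S)$ be a pair of finite ordered simplicial complexes that is homotopy equivalent to $(S^a\cup_\alpha e^n,S^a)$. We view them as simplicial sets, pointed at a vertex of $S$. Let $z$ generate $H_n(K)\cong H_n(K,S)\cong\Z$. Let $\tau:K_n\to\Z_2$ be a cocycle that vanishes on degenerate simplices and is non-zero on $z$.

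The game has $n+1$ players. Its clauses are the $n$-simplices of $K$, including the degenerate ones. Each player receives one of the $n+1$ faces, and the required parity is $\tau$. Take for $e_0$ the degenerate simplex at the base point. Then $F=F[K]_n$, the maps $p_i$ are the face maps, and $\sgn$ is obtained by evaluating $\tau$ on the abelianization.

An element of $F$ whose faces are all trivial represents a class in $\pi_nF[K]\cong\pi_{n+1}(\Sigma K)$. Abelianization induces the Hurewicz map to $H_{n+1}(\Sigma K)\cong H_n(K)$. By the exact sequence of the pair $(\Sigma K,\Sigma S)$, the image of this map is generated by $\mathrm{ord}(\alpha)\,z$, on which $\tau$ vanishes. So the game has no refutation, and Theorem~\ref{thm:main} gives a perfect finite-dimensional strategy.

Next we check that $c!$ annihilates $\pi_{n-1}(F[S]/\gamma_c)$. The layers $\gamma_h/\gamma_{h+1}$ of $F[S]$ are the Lie powers of $F[S]^{\mathrm{ab}}$. For $h=1$, the group $\pi_{n-1}$ of the layer is $H_{n-1}(S)=0$. For $h\geq2$, multiplication by $h$ on the layer factors naturally through the $h$-th tensor power, by the Dynkin--Specht--Wever identity \cite[Chapter~5]{MKS}. The homotopy of this tensor power is concentrated in degree $ha>n-1$. So $h$ annihilates $\pi_{n-1}$ of the layer, and the long exact sequences give the assertion.

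It follows that $\alpha=c!\,\beta$ maps to zero under $S\to F[S]/\gamma_c$. Thus the image of the $n$-cell in $\pi_n(F[K]/\gamma_c,F[S]/\gamma_c)$ has zero boundary, and comes from a class in $\pi_n(F[K]/\gamma_c)$. This class maps to $\pm z$ in $H_n(K)$. It is represented by an element $w\in F$ whose faces all lie in $\gamma_c$, and $\sgn(w)=-1$. Hence $w$ is a $c$-refutation, and Lemma~\ref{lem:sound} completes the proof.
\end{proof}

\end{document}
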